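# THE LANG–SILVERMAN CONJECTURE OVER FUNCTION FIELDS OF POSITIVE CHARACTERISTIC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over function fields of characteristic $p>0$, we show that the Lang–Silverman conjecture is false in every dimension $g\ge 2$, and that it becomes true for all abelian varieties when the Faltings height is replaced by its minimum over the isogeny class. For simple ordinary semistable varieties with bad reduction, we also find the optimal power of the Faltings height itself.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, $B$ a smooth projective curve over $k$ of genus $q$ and gonality $\gamma$, and $K=k(B)$. Let $A$ be an abelian variety of dimension $g$ over $K$, $L$ a symmetric ample line bundle on $A$, and $\hat h_L$ the Néron–Tate height relative to $K$. We write $h(A)$ for the degree of the Hodge bundle of the Néron model, and $f(A)$ for the degree of the conductor. For $P\in A(K)$, let $A_P$ be the identity component of the Zariski closure of $\mathbb ZP$. In this setting the conjecture of Lang and Silverman [17] reads as follows.

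**Conjecture 1.1** (Lang–Silverman conjecture)**.** There is $c(g,K)>0$ such that, if $A$ has trivial $K/k$-trace and $A_P=A$, then
$$\hat h_L(P)\ge c(g,K)\max\{1,h(A)\}.$$

In characteristic $0$, this was proved by Hindry and Silverman [8] for $g=1$ and by Looper and Yap [11] for all $g$. Gao and Gu [7] gave a second proof, with explicit constants. In characteristic $p$, the uniform bounds known to us concern elliptic curves and involve the inseparable degree of the $j$-invariant (see [7, Theorem 1.6]). Our first result is negative.

**Theorem 1.2.** *For every $p$ and $g\ge2$, there are a field $K$ as above and geometrically simple, non-isotrivial, semistable abelian varieties $(A_n,L_n)$ of dimension $g$ over $K$, with non-torsion points $P_n\in A_n(K)$, such that $h(A_n)\to\infty$ and*

(1) *$A_n$ is ordinary and has a place of bad reduction, $L_n$ defines twice a principal polarization, and $\hat h_{L_n}(P_n)=O(h(A_n)^{1/g})$.*

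*For $g\ge3$ one can require, in place of* (1), *that*

(2) *$\mathrm{End}_{\overline K}(A_n)=\mathbb Z$, and $(L_n^g)$ and $\hat h_{L_n}(P_n)$ are independent of $n$.*

Each sequence is defined over a single global field. The varieties in (1) are mutually isogenous and have nonzero Kodaira–Spencer map. So they also disprove the Hindry–Pacheco conjecture as formulated in [11, Conjecture 1.4], which is proposed there as a route to characteristic $p$. Nevertheless, there is a uniform lower bound with no hypothesis on $A$.

**Theorem 1.3.** *There is $c=c(g,p,\gamma)>0$ such that every $P\in A(K)$ with $\hat h_L(P)\ne0$ satisfies*
$$\hat h_L(P)\ge c\,(1+f(A_P)).$$

**Corollary 1.4.** *Conjecture 1.1 holds, with a constant $c(g,p,q)$, if $h(A)$ is replaced by the minimum of $h$ over the $K$-isogeny class of $A$. It holds as stated for those $A$ whose Kodaira–Spencer map $\omega_A\to \mathrm{Lie}(A^\vee)\otimes\Omega_K$ is injective.*

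**Theorem 1.5.** *If $A$ is geometrically simple, ordinary and semistable, with $s\ge1$ places of bad reduction, then every non-torsion $P\in A(K)$ satisfies*
$$\hat h_L(P)\ge c(g,p,q)\,h(A)^{1/g}s^{1-1/g}.$$

By Theorem 1.2(1), the exponent $1/g$ is optimal.

We follow Hindry and Silverman in using a height–conductor inequality to find many places with small component groups. The use of Zarhin's trick and Weil restriction is as in [11] and [7], and the combination of modified norms, jets and a zero estimate follows [7]. Two further ingredients are needed in characteristic $p$. One is an inseparable descent which lowers $h(A)$ and loses no rational point. It builds on the use of Harder–Narasimhan filtrations and height one subgroups by Rössler [16] and Yuan [18]. The other is a local estimate at wildly ramified places which grows with the Swan conductor.

## 2. Notations and ideas

Here we state five auxiliary results and deduce the lower bounds from them. The five results are proved in §§3–5, and Theorem 1.2 in §6.

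Let $Z$ be an abelian variety of dimension $n\geq1$ over $K$, with a rigidified symmetric ample line bundle $L$, and put $\nu=(L^n)^{1/n}$. Let $K'=k(B')$ be a finite extension over which $Z$ is semistable, and $\omega_Z$ the Hodge bundle on $B'$. We have $\deg\omega_Z=\deg\omega_{Z^\vee}\ge0$ (see [6, V.2–3] and [12, IX]). For a vector bundle $E$, set $\bar\mu_{\max}(E)=\lim_e p^{-e}\mu_{\max}(F^{e*}E)$, where $F$ is Frobenius, and define $\bar\mu_{\min}$ similarly. The number
$$\mu(Z)=\bar\mu_{\max}(\omega_Z)/[K':K]\ge0$$
does not depend on $K'$.

Put $\ell=3$ if $p\neq 3$, and $\ell=5$ if $p=3$. Then $Z$ is semistable over $K_Z=K(Z[\ell])$, and $G=\mathrm{Gal}(K_Z/K)$ has order at most $5^{4n^2}$. For a place $w$ of $K_Z$, let $i_w$ be the largest $i\ge1$ for which the lower ramification group $G_{w,i}$ is nontrivial, and let $i_w=0$ if there is none. Set $b(Z)=\sum(1+i_w)$, where $w$ runs over the places above the bad places of $Z$. The formulas for the conductor and the different in terms of the groups $G_{w,i}$ give
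$$f(Z)/2n\le b(Z)\le |G|^2f(Z),\qquad \mathrm{ord}_w(\mathfrak d_{K_Z/K})\le |G|(1+i_w).\tag{2.1}$$

**Proposition 2.1.** *There are $C=C(g,p)$ and a $K$-isogeny $\phi:A'\to A$ with $\phi(A'(K))=A(K)$ such that:*

(1) *$h(A')$, and $\mu(Z)$ for every nonzero abelian subvariety $Z$ of $(A'\times A'^\vee)^4$, are at most $C(1+q+f(A))$;*

(2) *if $A$ is ordinary and semistable, then $h(A)\le\deg\phi\cdot h(A')$;*

(3) *if the Kodaira–Spencer map of $A$ is injective, then $\phi$ is the identity.*

Let $w$ be a place of $K'$, normalized so that a uniformizer has absolute value $e^{-1}$. Let $\mathbb C_w$ be the completed algebraic closure of $K'_w$. Raynaud's uniformization [2] gives the cocharacter lattice $\Gamma_w$ of the toric part, of rank $r$, a period lattice $\Lambda_w\subset\Gamma_w$, and a homomorphism
$$\mathrm{trop}_w:Z(\mathbb C_w)\to\Sigma_w=(\Gamma_w\otimes\mathbb R)/\Lambda_w$$
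sending $Z(K'_w)$ into $\Gamma_w/\Lambda_w$. The bundle $L$ defines a Euclidean product with $\langle\Lambda_w,\Gamma_w\rangle\subset\mathbb Z$. We set
$$\rho_w=\max_{y\in\Sigma_w}\mathrm{dist}(y,0)^2,\qquad \lambda_w=\min_{0\ne y\in\Gamma_w}|y|^2 .$$
Thus $\rho_w=0$ exactly at the places of good reduction. If $\rho_w>0$, then
$$4\rho_w\ge\max\{1,\lambda_w\},\qquad [\Gamma_w:\Lambda_w]\le\min\left\{(4\rho_w)^r,\ \left(1+2\sqrt{\rho_w/\lambda_w}\right)^r\right\}.\tag{2.2}$$
For the first inequality, take half of a shortest vector of $\Lambda_w$. For the second, use $[\Gamma_w:\Lambda_w]\le\mathrm{covol}(\Lambda_w)^2$ and a packing of balls, respectively.

We give $L$ its canonical metrics, and $H_m=H^0(Z_{K'},L^m)$ the supremum norms $\|\cdot\|_w$ on $H_m\otimes\mathbb C_w$. The formal group of the semiabelian model defines an open unit polydisc around each point of $Z(\mathbb C_w)$.

Fix an integer $a\ge2$. A set $\Xi\subset Z(K')$ is called *$(R,\eta)$-confined at $w$* if some nonzero $s\in H_a\otimes\mathbb C_w$ satisfies $\|s(y)\|\le e^{-R}\|s\|_w$ on the open polydiscs of radius $e^{-\eta}$ around all points of $\Xi$.

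**Lemma 2.2.** *In each row of Table 1, $\Xi$ is $(R,\eta)$-confined at $w$. For types II and III we assume $K'=K_Z$ and $a=\ell|G|$.*

TABLE 1. Confinement at bad places

| Type | Condition on $w$ | $\Xi$ | $R$ | $\eta$ |
|---|---|---|---|---|
| I | $\rho_w>0$ | $Z(K')\cap\ker \mathrm{trop}_w$ | $\rho_w/4$ | $0$ |
| II | $i_w\ge1$ | $Z(K)$ | $i_w$ | $i_w$ |
| III | $\rho_w=0$, and $w$ lies above a bad place | $Z(K)$ | $1$ | $1$ |

A finite set $\Xi$ is called *$\tau$-determining* if, for all large $m$, no nonzero element of $H_m$ vanishes to order $\ge\tau m$ at every point of $\Xi$. By Bézout's theorem for $L^3$, the set $\{0\}$ is $3^n(L^n)$-determining.

**Lemma 2.3.** *Let $N\ge0$ and $Q\in Z(K)$, with $Q$ non-torsion if $N\geq 1$. Set $\Xi=\{0,Q,\dots,nNQ\}$ and $\tau=4n\nu(N+1)^{-1/n}$.*

(1) *If $Z$ is geometrically simple, then $\Xi$ is $\tau$-determining.*

(2) *If $\tau<1$ and $\Xi$ is not $\tau$-determining, then $jQ\in Z_1$ for some $j\ge1$ and some abelian subvariety $Z_1\ne Z$ over $K$. Both $j$ and $\deg_LZ_1$ are bounded in terms of $n$ and $N$.*

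**Proposition 2.4.** *Let $\Xi\subset Z(K)$ be $\tau$-determining, and $(R_w,\eta_w)$-confined at each $w$ in a finite set $T$. Assume $R_w>0$, $\eta_w\geq0$ and $\rho_w\le\theta R_w$ on $T$. Then, for some $c=c(n,a,\theta)>0$,*
$$c\sum_{w\in T}R_w\le[K':K]\Big(\max_{x\in\Xi}\hat h_L(x)+\tau\mu(Z)\Big)+\tau\sum_{w\in T}\eta_w .$$

**Proposition 2.5.** *If $Z$ is geometrically simple, then $\sum_{\rho_w>0}\nu/\lambda_w\le C(n)[K':K]\mu(Z)$.*

Granting these, we first obtain a dichotomy.

**Proposition 2.6.** *Assume $(L^n)\le\Delta$, $f(Z)\ge1$ and $\mu(Z)\le Mf(Z)$. Let $Q\in Z(K)$ be non-torsion. Then either $\hat h_L(Q)\ge cf(Z)$, or a bounded positive multiple of $Q$ lies in a proper abelian subvariety over $K$ of bounded degree. The constant $c>0$ and the bounds depend only on $n,\Delta,M$.*

*Proof.* Take $K'=K_Z$, $a=\ell|G|$ and $b=b(Z)$. By (2.1), $[K':K]\mu(Z)\le Cb$. Proposition 2.4, applied to $\{0\}$ and all places of type I, gives $\sum\rho_w\le C_1b$.

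Let $T$ be the set of $w$ above bad places with $\rho_w\le2C_1(1+i_w)$. Then $\sum_T(1+i_w)\ge b/2$. Assign to $w\in T$ type II if $i_w\ge1$, type I if $i_w=0<\rho_w$, and type III otherwise. By Table 1 and (2.2),
$$R_w\ge(1+i_w)/16,\qquad \rho_w\le32C_1R_w,\qquad\eta_w\le R_w .$$
In particular $b\le32\sum_TR_w$. At the places of type I we have $\rho_w\le2C_1$, so one bounded integer $j\geq1$ kills all their groups $\Gamma_w/\Lambda_w$.

Apply Lemma 2.3 to $jQ$, with $N$ so large that $\tau<1$. Either the second alternative holds, or Proposition 2.4 gives
$$c_1\sum_TR_w\le |G|(nNj)^2\hat h_L(Q)+\tau(32C+1)\sum_TR_w ,$$
with $c_1$ independent of $N$. Choose $N$, in terms of $n,\Delta,M$, so that also $\tau(32C+1)\le c_1/2$. Then (2.1) gives the first alternative. □

*Proof of Theorem 1.3.* We first allow $c$ to depend on $q$. We argue, for all dimensions at once, by induction on the number of isogeny classes of $K$-simple factors of $A$.

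If $f(A)=0$, then $\hat h_L(P)$ is the degree along $P$ of the rigidified extension of $L$ to the abelian scheme. It is an integer, and we are done. So assume $f(A)\ge1$.

Lift $P$ to $P'\in A'(K)$ by Proposition 2.1, and put $X=(A'\times A'^\vee)^4$. Zarhin's trick [12, IX.1] gives a principal polarization on $X$ over $K$ whose restriction to the first factor is the polarization of $\phi^*L$. Let $\mathcal L$ be the pull-back of the Poincaré bundle by its graph, and $Q\in X(K)$ the image of $P'$. Then $\deg_{\mathcal L}X$ depends only on $g$, the variety $X_Q$ is isogenous to $A_P$, and $\hat h_{\mathcal L}(Q)=2\hat h_L(P)$.

Suppose that $Z\subset X$ has bounded degree, contains a bounded multiple of $Q$, and has every simple factor of $A$ as an isogeny factor. This holds for $Z=X$. The conductor is additive and invariant under isogeny, so $f(Z)\ge f(A)/g$. Hence $\mu(Z)\le M(g,p,q)f(Z)$. By Proposition 2.6, either $\hat h_L(P)\ge cf(A)$, which suffices, or we can replace $Z$ by a smaller subvariety of bounded degree.

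If the first case never occurs, then after at most $8g$ steps we reach a $Z$ which lacks a simple factor of $A$. It is nonzero because $\hat h_{\mathcal L}(Q)\neq0$. The induction hypothesis, applied to the multiple of $Q$ in $Z$, gives the bound.

Finally, choose a separable map $B\to\mathbb P^1$ of degree $\gamma$. Let $Y=\mathrm{Res}_{K/k(t)}A$, with the norm of $L$. The point $P\in Y(k(t))$ has height $\hat h_L(P)$ relative to $k(t)$. Since $(Y_P)_K$ maps onto $A_P$, we have $f(A_P)\le f((Y_P)_K)\le\gamma f(Y_P)$. So the case $q=0$, in dimension $g\gamma$, proves the theorem. □

*Proof of Corollary 1.4.* By the Lang–Néron theorem [5], $\hat h_L(P)\ne0$. Now combine Theorem 1.3 with Proposition 2.1(1) and (3). □

*Proof of Theorem 1.5.* Take $Z=A'$ with the bundle $\phi^*L$, a lift $P'$ of $P$, $K'=K$ and $a=2$. Since $f(A)\le 2gs$, Proposition 2.1 gives
$$\mu(Z)\le Cs,\qquad \nu^g\ge\deg\phi\ge h(A)/Cs .$$
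By Lemma 2.3(1), $\{0\}$ is $4g\nu$-determining. So Propositions 2.4 and 2.5 give $\sum(\rho_w/\nu+\nu/\lambda_w)\le C_1s$, the sum being over the bad places. Hence there is a set $T$ of at least $s/2$ bad places where $\rho_w\le2C_1\nu$ and $\lambda_w\ge\nu/2C_1$.

By (2.2), $\rho_w\ge\nu/8C_1$ on $T$, and one bounded integer $j\geq1$ kills $\Gamma_w/\Lambda_w$ for all $w\in T$. Lemma 2.3(1) and Proposition 2.4, applied to $jP'$, now give
$$c_1\nu s\le(gNj)^2\hat h_L(P)+4gC(N+1)^{-1/g}\nu s .$$
Taking $N$ large, we get $\hat h_L(P)\ge c\nu s$. □

## 3. Inseparable descent

In this section we prove Proposition 2.1. Take $K'=K_A$, with Galois group $G$, and let $S\subset B'$ be the set of places above the bad places. These data are unchanged by isogenies of $p$-power degree. Put
$$\Omega=\Omega_{B'}(\log S),\qquad d=\max\{1,\deg\Omega\},\qquad\omega=\omega_A .$$
By (2.1) and Hurwitz's formula, $d\le C(1+q+f(A))$. For a bundle $E$ of rank $r$ on $B'$, we have by [10, Corollary 6.2]
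$$\bar\mu_{\max}(E)\le\mu_{\max}(E)+(r-1)d/p,\qquad\bar\mu_{\min}(E)\ge\mu_{\min}(E)-(r-1)d/p .\tag{3.1}$$

Let $\mathcal A$ and $\mathcal A^\vee$ be the semiabelian models over $B'$, and $V:\omega\to F^*\omega$ the Verschiebung. The space $H^1_{dR}(A_{K'})$ extends to a bundle $\mathcal D$ on $B'$ with the following properties.

- $\omega$ is a subbundle of $\mathcal D$, and $\mathcal D/\omega\subset\mathrm{Lie}\,\mathcal A^\vee$.
- The Gauss–Manin connection satisfies $\nabla\mathcal D\subset\mathcal D\otimes\Omega$.
- Frobenius induces an injection $F^*\mathrm{Lie}\,\mathcal A^\vee\to\mathcal D$, whose generic image is horizontal and killed by $V$.

For the principally polarized variety $(A\times A^\vee)^4$, we pull back the logarithmic de Rham bundle from a toroidal compactification [6, VI.1.1 and VI.4.2]. The last map comes from the $p$-th power map from $\mathcal O$ to the logarithmic de Rham complex. For $A$, we intersect this bundle with $H^1_{dR}(A_{K'})$.

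Let $W\subset\omega$ be a subbundle with $V(W)\subset F^*W$. Then $W^\perp$ is a $p$-Lie subalgebra, so it is the Lie algebra of a finite flat subgroup $\mathcal N\subset\mathcal A$ of height one. Frobenius factors as
$$\mathcal A\xrightarrow{\psi}\mathcal A''=\mathcal A/\mathcal N\xrightarrow{\chi}\mathcal A^{(p)},$$
and $\psi^{(p)}\chi$ is the Frobenius of $\mathcal A''$. There is an exact sequence
$$0\to F^*(\omega/W)\xrightarrow{\chi^*}\omega_{A''}\xrightarrow{\psi^*}W\to0 .\tag{3.2}$$
Indeed, $\mathrm{coker}\,\psi^*=\omega_{\mathcal N}=\omega/W$. The sheaf $\mathrm{coker}\,\chi^*=\omega_{\ker\chi}$ is locally free of the same rank as $W$ and maps onto $W$. Finally $\ker\chi^*$ contains $F^*W$ and has the same rank.

**Lemma 3.1.** *Suppose also that $W$ is nonzero, $G$-stable and horizontal, and that $\mu_{\min}(W)>d$. Then there is a $K$-isogeny $\phi:A'\to A$ of degree $p^{\mathrm{rk}\,W}$ with $\phi(A'(K))=A(K)$ and*
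$$\deg\omega_{A'}=\deg\omega-(1-1/p)\deg W .$$

*Proof.* Since $W$ is $G$-stable, $A''$, $\psi$ and $\chi$ are defined over $K$. On $H^1_{dR}$, the kernel of Frobenius is the Hodge subspace. As $\psi^{(p)}\chi=F$, the kernel of $\psi^*$ on $H^1_{dR}(A'')$ lies in $\omega_{A''}$. Thus $\omega_{A''}=(\psi^*)^{-1}(W)$ at the generic point. This space is horizontal, so the Kodaira–Spencer class of $A''$ vanishes.

Hence, for $t\in K\setminus K^p$, the derivation $d/dt$ lifts to a vector field on $A''$ tangent to the zero section. Its $p$-th power is vertical and vanishes at $0$, so it is zero. By Cartier descent, $A''=A_0\times_{K^p}K$. In other words, $A''=A'^{(p)}$ for some $A'$ over $K$.

Homomorphisms of abelian varieties descend along purely inseparable extensions [5]. So $\chi=\phi^{(p)}$ for an isogeny $\phi:A'\to A$. From $\chi\psi\phi=F_A\phi=\chi F_{A'}$ we get $\psi\phi=F_{A'}$. The formula for $\deg\omega_{A'}$ follows from (3.2).

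It remains to lift points. For $x\in A''(K)=A_0(K)$, pulling back invariant forms gives a $K$-linear map $\delta(x):\omega_{A'',K}\to\Omega_{K/K^p}=\Omega_K$. It is additive in $x$, and it vanishes exactly when $x\in A_0(K^p)=F_{A'}(A'(K))$.

We claim that $\delta(x)$ extends to a map $\omega_{A''}\to\Omega$ on $B'$. This is clear at the places of good reduction. At $w\in S$, the Raynaud uniformization of $A''$ is defined over $(K'_w)^p$, and $x$ lifts to the product of an integral point and a point of the torus. The first contributes no pole. The second contributes logarithmic derivatives, which have at most simple poles.

Now let $P\in A(K)$. Since $\chi\psi P=F_AP$, the map $\delta(\psi P)$ kills the image of $\chi^*$. By (3.2) it factors through a map $W\to\Omega$, which is zero because $\mu_{\min}(W)>d$. Hence $\psi P=F_{A'}P'=\psi\phi P'$ for some $P'\in A'(K)$. As $\psi$ is injective on points, $P=\phi P'$. □

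Put $\kappa=gd$, $t_0=\kappa$ and $t_{j+1}=pt_j+\kappa$.

**Lemma 3.2.** *If there is no $W$ as in Lemma 3.1, then $\mu_{\max}(\mathrm{Lie}\,\mathcal A^\vee)\le\kappa$ and $\mu_{\max}(\omega)\le t_g$.*

*Proof.* Suppose that the first Harder–Narasimhan piece $U$ of $\mathrm{Lie}\,\mathcal A^\vee$ has slope $u>\kappa$. By (3.1), $\mu_{\min}(F^*U)\ge pu-\kappa>u$. So $F^*U\to\mathcal D/\omega$ is zero. The saturation $W$ of $F^*U$ in $\omega$ is then $G$-stable, horizontal and killed by $V$, and $\mu_{\min}(W)>d$. This proves the first bound.

Suppose next that $\mu_{\max}(\omega)>t_g$. The bundle $\omega$ has at most $g-1$ other slopes, so some interval $(t_j,t_{j+1}]$ with $0\le j<g$ contains none of them. Let $W$ be the part of the Harder–Narasimhan filtration with slopes $>t_{j+1}$. By (3.1) and the first bound,
$$\mu_{\max}(F^*(\omega/W))\le t_{j+1},\qquad\mu_{\max}((\mathcal D/W)\otimes\Omega)\le t_j+d\le t_{j+1}.$$
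Hence the linear maps from $W$ to these two bundles, induced by $V$ and $\nabla$, vanish. So $W$ is as in Lemma 3.1. □

*Proof of Proposition 2.1.* We apply Lemma 3.1 as long as possible. The nonnegative integer $\deg\omega$ drops each time, so we stop at some $A'$. A horizontal $W\subset\omega$ lies in the kernel of the Kodaira–Spencer map, which proves (3).

If $A$ is ordinary, then $V:\omega/W\to F^*(\omega/W)$ is generically bijective, so $\deg W\le\deg\omega$. Thus each step divides $\deg\omega$ by at most $p$, which proves (2).

By Lemma 3.2, (3.1) and $\deg\omega_{A'}=\deg\omega_{A'^\vee}\ge0$, the asymptotic slopes of $\omega_{A'}$ and $\omega_{A'^\vee}$ lie in $[-Cd,Cd]$. Let $Z\subset X=(A'\times A'^\vee)^4$. The map $\omega_X\to\omega_Z$ is generically surjective, so $\bar\mu_{\min}(\omega_Z)\ge-Cd$. The map $X^\vee\to Z^\vee$ is smooth and surjective, so $\omega_{Z^\vee}\subset\omega_{X^\vee}$ and $\deg\omega_Z=\deg\omega_{Z^\vee}\le8gCd$. These two inequalities bound $\mu(Z)$.

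Finally, the trace $\mathrm{Res}_{K'/K}A'_{K'}\to A'$ extends to a map from $\mathrm{Res}_{B'/B}\mathcal A'$ to the Néron model. So the Lie algebra of the Néron model contains the trace of $\mathrm{Lie}\,\mathcal A'$. Using dual bases for the trace form, we see that its pull-back to $B'$ contains $\mathfrak d_{K'/K}\,\mathrm{Lie}\,\mathcal A'$. Therefore $|G|\,h(A')\le\deg\omega_{A'}+g\deg\mathfrak d_{K'/K}$, and (2.1) completes the proof of (1). □

## 4. Local calculations

We fix $w$ and drop it from the notation. Let us recall the description of sections in [2] (see also [9]). The pull-back of $L$ to the Raynaud extension $\mathbb G$ comes from the abelian quotient of $\mathbb G$, and so has a model metric. Above $y\in\Gamma\otimes\mathbb R$, the canonical metric is the model metric multiplied by $\exp(-|y|^2/2-l(y))$, for a linear form $l$.

A section of $L^m$ has a Fourier expansion indexed by the characters $\chi\in\Gamma^\vee$, and its supremum above a rational $y$ is the maximum of the suprema of its terms. The term $\chi$ contributes $c_\chi\exp(-m|y-y_\chi|^2/2)$, where $m\langle y_\chi,\cdot\rangle=-\chi-ml$. The constant $c_\chi$ depends only on $y_\chi$ modulo $\Lambda$.

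Grouping the terms, we get a decomposition $H_m\otimes\mathbb C_w=\bigoplus_{u\in\Sigma(m)}H_{m,u}$ into spaces of equal dimension. Here $\Sigma(m)\subset\Sigma$ is a coset of a finite group containing the $m$-torsion. For $s=\sum s_u$ we have
$$|s|_y:=\sup_{\mathrm{trop}(x)=y}\|s(x)\|=\max_u\|s_u\|\exp\left(-\tfrac m2\,\mathrm{dist}(y,u)^2\right).\tag{4.1}$$
In particular $\|s\|=\max\|s_u\|$. The norms $|\cdot|_y$ are multiplicative. On each open unit polydisc, trop is constant and $L$ has an analytic trivialization of constant norm.

Let us now prove Lemma 2.2, type by type.

**Type I.** Choose $y$ with $\mathrm{dist}(y,0)=\sqrt\rho$. Since $a\ge2$, there is $u\in\Sigma(a)$ within $\sqrt\rho/2$ of $y$. For nonzero $s\in H_{a,u}$, (4.1) gives $|s|_0\le e^{-a\rho/8}\|s\|\le e^{-\rho/4}\|s\|$. As trop vanishes on the unit polydiscs around $\Xi$, we may take $\eta=0$.

**Type II.** Choose $\sigma\ne1$ in $G_{w,i}$, where $i=i_w$. Then $|\sigma c-c|\le e^{-i}|c|$ for all $c\in K'_w$, and $\sigma$ acts on $H_a\otimes K'_w$ by a semilinear isometry. We claim that there is $s_0\ne0$ in this space with
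$$\|\sigma s_0-s_0\|=\|s_0\|.$$

Suppose not, so that $\|\sigma s-s\|<\|s\|$ for all $s\neq0$. Since $K'=K(Z[\ell])$, there is $z\in Z[\ell]$ with $\sigma z\ne z$. Since $\ell\mid a$, translation by $z$ lifts to $L^a$. The lift induces an operator $\tilde z$ which multiplies all norms by the same constant. Hence the *linear* operator $T=\sigma\tilde z\sigma^{-1}\tilde z^{-1}$ also satisfies $\|Ts-s\|<\|s\|$ for all $s\neq 0$. The nonzero values of the norm lie in finitely many cosets of $e^{\mathbb Z}$, so $T-1$ has operator norm $<1$. Thus all eigenvalues of $T$ reduce to $1$.

On the other hand, $T$ lifts translation by a point of order $\ell$, and $L^a$ is very ample. So $T^\ell$ is a scalar and $T$ is not. Therefore the ratio of two of its eigenvalues is a primitive $\ell$-th root of unity. Since $\ell\ne p$, this is a contradiction.

Put $s=\sigma s_0-s_0$. For $x\in Z(K)$, write $s_0(x)=c\,\xi$ with $\xi$ a $K$-rational basis of $L^a_x$. Then $s(x)=(\sigma c-c)\xi$, so $\|s(x)\|\le e^{-i}\|s\|$. The Taylor coefficients of $s$ at $x$ are bounded by $\|s\|$. Hence the same inequality holds on the polydisc of radius $e^{-i}$.

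**Type III.** Here $Z$ has good reduction at $w$ but not at the place below, so there is $\sigma\ne1$ in the inertia group. The canonical metric is a model metric, so nonzero norms of $K'_w$-rational vectors lie in $e^{\mathbb Z}$. We may therefore scale $\tilde z$ to be an isometry. The preceding argument, applied to vectors of norm one, gives $s_0$ with $\|\sigma s_0-s_0\|=\|s_0\|=1$.

The ramification index divides $a$, so we can choose $\xi$ of norm one. Then $|c|\le1$ and $|\sigma c-c|\le e^{-1}$, and we conclude as before. □

One section which is small on a set produces many.

**Lemma 4.1.** *Let $0\ne s\in H_a\otimes\mathbb C_w$, $R>0$, $\rho\le\theta R$, and $U=\{x:\|s(x)\|\le e^{-R}\|s\|\}$. For all large multiples $m$ of $2a$, there is a subspace of $H_m\otimes\mathbb C_w$ of dimension at least $c(n,a,\theta)\dim H_m$ whose elements $t$ satisfy*
$$\sup_U\|t(x)\|\le e^{-mR/4a}\|t\|.$$

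*Proof.* Choose $u_0$ with $\|s_{u_0}\|=\|s\|$, and let $D\subset\Sigma$ be the ball of radius $\sqrt{R/a}$ around $u_0$. By (4.1), $|s|_y\ge e^{-R/2}\|s\|$ on $D$. Scaling the Voronoi cell of $\Lambda$ shows that $D$ has Haar measure at least $\min\{1,(a\theta)^{-n/2}\}$.

Write $m=2aj$, and consider $s^j\cdot\bigoplus_{u\in D}H_{aj,u}$. The sets $\Sigma(aj)$ equidistribute and $\dim H_{aj}=2^{-n}\dim H_m$, so this space has the required dimension. Let $t=s^jt'$ belong to it, and choose $u\in D$ with $\|t'_u\|=\|t'\|$. Then
$$\|t\|\ge|t|_u\ge e^{-jR/2}\|s\|^j\|t'\|,\qquad\sup_U\|t(x)\|\le e^{-jR}\|s\|^j\|t'\| .\qquad\square$$

## 5. Zero estimate and slope inequalities

The proof of Lemma 2.3 propagates multiplicities along sums of a curve, in the manner of Nakamaye [14]. We use differential operators of all orders, so that the characteristic plays no role.

*Proof of Lemma 2.3.* We work over $\overline K$. For a subset $Y$ of $Z$, write $Y^{[j]}$ for the $j$-fold sum $Y+\dots+Y$. Let $Y$ be finite, and $C$ an irreducible curve with
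$$(L\cdot C)\le\varepsilon\sum_{x\in Y}\mathrm{mult}_xC.\tag{5.1}$$
Put $t=\lfloor(m+2)\varepsilon\rfloor+1$. We claim that, *if $C-C$ generates $Z$, a section $s$ of $L^m$ vanishing to order $\ge nt$ on $Y^{[n]}$ is zero.*

The sheaf of differential operators $L^m\to L^{m+2}$ of order $\le e$ is a successive extension of copies of $L^2$. Since $L^2$ is globally generated and $H^1(L^2)=0$, this sheaf is globally generated.

Suppose that $s$ has order $\ge e+t$ on $y+Y$. For each global operator $\partial$ of order $\le e$, the section $\partial s$ has order $\ge t$ on $y+Y$, so it vanishes on $y+C$ by (5.1). Hence $s$ has order $>e$ on $y+C$. By induction, $s$ has order $>(n-j)t$ on $C^{[j]}+Y^{[n-j]}$ for $1\le j\le n$. Since $C^{[n]}=Z$, the claim follows.

Now take $Y=\{0,Q,\dots,NQ\}$ and $\varepsilon=\tau/2n$. The Seshadri constant of $L$ at $Y$ is at most $\nu(N+1)^{-1/n}=\varepsilon/2$, so a curve $C$ with (5.1) exists. If $C-C$ generates $Z$, the claim shows that $\Xi=Y^{[n]}$ is $\tau$-determining. This proves (1).

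In case (2), $C-C$ generates an abelian subvariety $Z_0$ of dimension $n_0$, with $0<n_0<n$. Put $Y_0=Y\cap C$. We translate $C$ into $Z_0$ and apply the claim there. Counting linear conditions as $m\to\infty$ gives
$$1\le\deg_LZ_0\le\#Y_0^{[n_0]}\cdot(n_0\varepsilon)^{n_0}.$$
Since $n_0\varepsilon<1$, we get $\deg_LZ_0\le nN+1$ and $\#Y_0\ge2$. So $j_0Q\in Z_0$ for some $1\le j_0\le N$.

Let $Z_1$ be the reduced identity component of the intersection of all Galois conjugates of $Z_0$. It is defined over $K$, because abelian subvarieties are defined over the separable closure [5]. It is already the identity component of the intersection of at most $n$ conjugates. That intersection contains $j_0Q$, and Bézout's theorem for $L^3$ bounds the number and the degrees of its components. This proves (2). □

For a space $E$ over $K'$ with norms on the $E\otimes\mathbb C_w$, set $\deg E=-\sum_w\log\|e_1\wedge\dots\wedge e_r\|_w$, where $(e_i)$ is a basis. Determinant norms are multiplicative in exact sequences with the subspace and quotient norms [3, §2]. For the supremum norms, we have
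$$\deg H_m\ge-o(m)\dim H_m .\tag{5.2}$$
To see this, fix sections $s_i$ of $L^2$ without common zeros. For each $j\geq1$, the sections $[j]^*s_i\in H_{2j^2}$ have the same norms as the $s_i$, and $\bigoplus H_m$ is a finite module over the ring which they generate. So $H_m$ has a basis of sections $t$ with $\sum_w\log\|t\|_w\le Cm/j^2+O_j(1)$, where $C$ is independent of $j$. Hadamard's inequality gives (5.2).

Tensor and symmetric powers of strongly semistable bundles are semistable (see [10, §6]). Therefore every subspace $E$ of the generic fiber of $\mathrm{Sym}^j\omega_Z\otimes L^m_x$, with the induced norms, satisfies
$$\deg E\le[K':K]\big(j\mu(Z)+m\hat h_L(x)\big)\dim E .\tag{5.3}$$

*Proof of Proposition 2.4.* For $w\in T$, let $U_w$ be the set of Lemma 4.1 attached to the confining section. Replace $\|\cdot\|_w$ by the supremum over $U_w$. This is a smaller norm. By Lemma 4.1 and (5.2), for large multiples $m$ of $2a$ the new degree of $H_m$ is at least
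$$\Big(c\sum_TR_w-o(1)\Big)m\dim H_m .$$

Filter $H_m$ by imposing, one after another and with $j$ increasing, the vanishing of the term of degree $j<\tau m$ at $x\in\Xi$. The filtration ends at zero, because $\Xi$ is $\tau$-determining. Each graded piece embeds in some $\mathrm{Sym}^j\omega_Z\otimes L_x^m$. By Cauchy's inequality, the embedding has norm at most $e^{j\eta_w}$ at $w\in T$, and at most $1$ elsewhere. We add the bounds (5.3) over the graded pieces, divide by $m\dim H_m$, and let $m\to\infty$. □

Proposition 2.5 is a non-archimedean form of Masser's matrix lemma (cf. [1]).

*Proof of Proposition 2.5.* Filter $H_m$ by the order of vanishing at $0$. By Lemma 2.3(1), the nonzero graded pieces $E_j\subset\mathrm{Sym}^j\omega_Z$ have $j<4n\nu m$.

Fix $w$ with $\rho_w>0$, and $y\in\Gamma_w$ with $|y|^2=\lambda=\lambda_w$. The part of $\mathbb G$ above the unit polydisc of $\mathbb G/y(\mathbb G_m)$ is the product of $\mathbb G_m$ and that polydisc. Let $u$ and $z$ be coordinates on the two factors. Then $(u-1,z)$ are integral coordinates at $0$.

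A section $s$ of norm $\le1$ becomes a series $\sum s_\alpha(u)z^\alpha$ such that, for a constant $\beta$ and all real $v$,
$$|s_\alpha(u)|\le\exp(m\lambda v^2/2+\beta v)\quad\text{on } |u|=e^v .$$
Suppose that $s$ has order $\geq j$ at $0$, and let $t=j-|\alpha|\ge0$. Then $s_\alpha=(u-1)^t\psi(u)$, where $\psi$ is analytic on $\mathbb G_m$ and $\psi(1)$ is the coefficient of $(u-1)^tz^\alpha$ in $s$. The number $|\psi(1)|$ is at most the geometric mean of the Gauss norms of $\psi$ at the radii $e^{\pm v}$. With $v=t/2m\lambda$, this gives
$$|\psi(1)|\le\exp(m\lambda v^2/2-tv/2)=\exp(-t^2/8m\lambda).$$

We have $\dim H_m=(\nu m)^n/n!$. Choose $\epsilon=\epsilon(n)>0$ so that, for large $m$, at most $\frac12\dim H_m$ monomials of degree $<4n\nu m$ have $t<\epsilon\nu m$. In each $E_j\otimes\mathbb C_w$, take the subspace on which the coefficients of these monomials vanish. These subspaces have total dimension at least $\frac12\dim H_m$. On them, the embedding in $\mathrm{Sym}^j\omega_Z$ has norm at most $\exp(-\epsilon^2\nu^2m/8\lambda_w)$, and it has norm at most $1$ everywhere. So (5.2) and (5.3) give
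$$\sum_{\rho_w>0}\frac{\epsilon^2\nu^2}{16\lambda_w}\le4n\nu\,[K':K]\,\mu(Z).\qquad\square$$

## 6. Construction of the examples

We prove Theorem 1.2. By extension of constants, we may assume $k=\overline{\mathbb F}_p$.

Consider an abelian scheme over a smooth connected quasi-projective variety $\mathcal M$, and a prime $\ell'\ne p$. A general linear curve section of $\mathcal M$ has the same $\ell'$-adic monodromy group as $\mathcal M$. Indeed, the Frattini subgroup of that group is open, and Bertini's irreducibility theorem applies to the corresponding finite étale cover.

**Case (1).** Let $E$ be a cyclic totally real field of degree $g$ in which $p$ splits completely. For instance, take the subfield of degree $g$ of $\mathbb Q(\zeta_r)$, where $r\equiv1 \bmod 2g$ is a prime modulo which $p$ is a nonzero $g$-th power. Let $\ell'$ be inert in $E$.

Let $\mathcal M$ be a component of the Hilbert modular variety over $k$ of principally polarized abelian varieties with $\mathcal O_E$-action and level $\ell$ structure. By [15], it is smooth, not proper, and generically ordinary, and its monodromy is open in $\mathrm{SL}_2(E\otimes\mathbb Q_{\ell'})$. The Hodge bundle is a sum of line bundles $\omega_{\mathfrak q}$ indexed by the primes $\mathfrak q\mid p$, and the Kodaira–Spencer map identifies $\bigoplus\omega_{\mathfrak q}^{2}$ with $\Omega_{\mathcal M}$.

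Compactify $\mathcal M$ so that the boundary is a divisor, and take a general linear curve section. We obtain $(A,\lambda)$ over its function field $K$. It is ordinary and semistable, and it has bad reduction where the curve meets the boundary. Every $\mathfrak q$-component of its Kodaira–Spencer map is nonzero. Open subgroups of the monodromy group act irreducibly on $V_{\ell'}(A)$, so $A$ is geometrically simple and non-isotrivial. After a finite separable extension of $K$, there is a non-torsion $P\in A(K)$.

Since $h(A)>0$, some $\mathfrak p\mid p$ has $\deg\omega_{\mathfrak p}>0$. Let $\psi_n:A\to A_n$ be the quotient by the connected part of $A[\mathfrak p^n]$, and put $P_n=\psi_nP$. This isogeny is a composite of $n$ partial Frobenius maps, each dividing out the $\mathfrak p$-part of the kernel of Frobenius. By (3.2), each step replaces $\omega_{\mathfrak p}$ by $F^*\omega_{\mathfrak p}$ and leaves the other $\omega_{\mathfrak q}$ unchanged. Thus
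$$h(A_n)=h(A)+(p^n-1)\deg\omega_{\mathfrak p}.$$
For $\mathfrak q\ne\mathfrak p$, the map $\psi_n$ is an isomorphism on the $\mathfrak q$-part of de Rham cohomology. So the Kodaira–Spencer map of $A_n$ is nonzero.

Let $n$ be a multiple of the narrow class number of $E$. By Dirichlet's unit theorem, $\mathfrak p^n$ has a totally positive generator $\alpha$ whose conjugates are all less than an integer $N=O(p^{n/g})$. The polarization $\lambda\alpha$ has kernel of order $p^{2n}$. Its subgroup $\ker\psi_n$ has order $p^n$, and it is isotropic because it is connected and its Cartier dual is étale. Hence $\lambda\alpha=\psi_n^\vee\lambda_n\psi_n$ for a principal polarization $\lambda_n$ of $A_n$ over $K$.

Let $L$ and $L_n$ be the pull-backs of the Poincaré bundles by the graphs of $\lambda$ and $\lambda_n$. Since $N-\alpha$ is totally positive, $L^N\otimes\psi_n^*L_n^{-1}$ is ample. Therefore
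$$\hat h_{L_n}(P_n)\le N\hat h_L(P)=O\big(h(A_n)^{1/g}\big).$$

**Case (2).** Here we move a subgroup $\alpha_p$, as in Moret-Bailly's pencils [13]. Consider a product of two supersingular and $g-2\ge1$ ordinary elliptic curves. Let $\mathcal M$ be a component of the smooth locus of the closure of its $\ell'$-power Hecke orbit, in the moduli space with level $\ell$ structure, where $\ell'\neq\ell,p$. The product is not supersingular, so the monodromy of $\mathcal M$ is the full symplectic group by Chai [4, Proposition 4.1]. The $a$-number is at least $2$ on $\mathcal M$.

Taking a curve section and a finite extension, we obtain a semistable, non-isotrivial $(A,L)$ over some $K$, with $\mathrm{End}_{\overline K}(A)=\mathbb Z$. We may assume that there are a non-torsion $P\in A(K)$ and a rank two subbundle $U\subset\mathrm{Lie}\,\mathcal A$ on which the $p$-th power map is zero.

Choose line subbundles $U_n\subset U$ with $\deg U_n\to-\infty$. Let $A\xrightarrow{\psi_n}A_n\xrightarrow{\chi_n}A^{(p)}$ be the factorization of Frobenius attached to $W=U_n^\perp$. Put $L_n=\chi_n^*L^{(p)}$ and $P_n=\psi_nP$. By (3.2) and $F_A^*L^{(p)}=L^p$,
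$$h(A_n)=h(A)-(p-1)\deg U_n,\qquad(L_n^g)=p^{g-1}(L^g),\qquad\hat h_{L_n}(P_n)=p\,\hat h_L(P).$$

In both cases, the initial data are defined over the function field of a curve over a finite field, and all later choices can be made over that field. □
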